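\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\pO}{\partial\Omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\oT}{\overline{T}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tp}{\widetilde{\psi}}
\newcommand{\tth}{\widetilde{\theta}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tD}{\widetilde{D}}

\title[Diffusive limit with general opacities]{On the diffusive limit of the radiative heat transfer system with general opacities: convergence and non-convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the diffusive limit of the radiative heat transfer system, with or without heat conduction, when the opacity depends on both frequency and temperature. No monotonicity is assumed, so that Kramers' law is allowed and the theory of accretive operators does not apply. For large ill-prepared data in a smooth bounded domain, we prove that the solutions are strongly compact and that every limit solves the Rosseland equation. If the boundary data are close to a Planck equilibrium, the whole family converges and the boundary value of the limit is given by the nonlinear Milne problem. We then show that this restriction cannot be removed. For an opacity with one temperature-activated absorption line, and for constant boundary data, the boundary value of the limit remembers the initial temperature for all time, and for a generic bounded initial temperature the diffusive limit does not exist.
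\end{abstract}
\keywords{Radiative transfer, Rosseland approximation, Non-accretive opacity, Milne problem, Compensated compactness, Relative entropy}

\maketitle
\tableofcontents

\section{Introduction}

In an optically thick body, radiation is expected to act as a nonlinear heat conduction. This is the Rosseland approximation, which is used for stellar interiors and for the cooling of glass. The opacity of a real material depends on the frequency of the photons and on the temperature. We study the approximation in this generality, for the system
\begin{align}
\e^2\partial_tT_\e-\e^2k\Delta T_\e&=\big\langle\kappa(\nu,T_\e)(\psi_\e-B(\nu,T_\e))\big\rangle,\label{eq:T}\\
\e^2\partial_t\psi_\e+\e\beta\cdot\nabla\psi_\e&=-\kappa(\nu,T_\e)(\psi_\e-B(\nu,T_\e)).\label{eq:psi}
\end{align}
The unknowns are the temperature $T_\e(t,x)$ and the intensity $\psi_\e(t,x,\beta,\nu)$, where $t>0$, $x$ lies in a smooth bounded domain $\Omega\subset\mathbb R^3$, $\beta\in\mathbb S^2$ and $\nu>0$. The parameter $\e$ is the scaled mean free path, $k\ge0$ is the conductivity, $\kappa$ is the opacity, and $\br f=\int_0^\infty\int_{\mathbb S^2}f\,d\beta d\nu$. The Planck function is normalized by
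\[
B(\nu,T)=\frac{15}{\pi^4}\frac{\nu^3}{e^{\nu/T}-1},\qquad \int_0^\infty B(\nu,T)\,d\nu=T^4.
\]
Let $n$ be the outward normal and $\Sigma_\pm=\{(x,\beta)\in\pO\times\mathbb S^2:\pm\beta\cdot n>0\}$. The initial and boundary conditions are
\begin{gather}
T_\e|_{t=0}=T_{\e0},\qquad\psi_\e|_{t=0}=\psi_{\e0},\label{eq:ic}\\
T_\e=T_b\ \text{ on }\pO,\qquad\psi_\e(\beta)=\alpha\psi_b(\beta)+(1-\alpha)\psi_\e(\beta')\ \text{ on }\Sigma_-,\label{eq:bc}
\end{gather}
where $\beta'=\beta-2(\beta\cdot n)n$ and $0<\alpha\le1$. If $k=0$, every condition involving $T_b$ is omitted. For $\kappa=k=1$, integration in $\nu$ gives the grey system of Ghattassi, Huo and Masmoudi \cite{GHM1}.

\subsection{Formal derivation of the limit system}
We usually omit the argument $\nu$ and write $B'=\partial_TB$. The system conserves energy:
\begin{equation}\label{eq:cons}
\partial_tE_\e+\dv j_\e=0,\qquad E_\e=T_\e+\br{\psi_\e},\quad j_\e=\e^{-1}\br{\beta\psi_\e}-k\nabla T_\e.
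\end{equation}
Equation \eqref{eq:psi} suggests $\psi_\e\approx B(T_\e)-\e\kappa^{-1}B'(T_\e)\beta\cdot\nabla T_\e$. Inserting this in \eqref{eq:cons} gives the Rosseland equation
\begin{equation}\label{eq:ross}
\partial_tE(\oT)=\Delta K(\oT),
\end{equation}
where
\[
E(T)=T+4\pi T^4,\quad K(T)=kT+\frac{4\pi}3\int_0^\infty G(\nu,T)\,d\nu,\quad G(\nu,T)=\int_0^T\frac{B'(\nu,s)}{\kappa(\nu,s)}\,ds.
\]
Near a point $(t,x)$ of the boundary, let $\eta$ be the depth divided by $\e$ and let $\mu=-\beta\cdot n(x)$. At leading order one finds the nonlinear Milne problem
\begin{equation}\label{eq:milne}
\begin{gathered}
-k\tT''=\br{\tS},\qquad\mu\partial_\eta\tp=-\tS,\qquad\tS=\kappa(\tT)(\tp-B(\tT)),\qquad\eta>0,\\
\tT(0)=T_b(t,x),\qquad\tp(0,\beta)=\alpha\psi_b(t,x,\beta)+(1-\alpha)\tp(0,\beta')\quad(\mu>0).
\end{gathered}
\end{equation}
Matched asymptotic expansions predict that $T_\e$ converges to the solution of \eqref{eq:ross} with boundary value $T_\infty(t,x)=\lim_{\eta\to\infty}\tT(\eta)$. We shall see that the equation is always correct, while the convergence and the boundary condition are not.

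\subsection{Main results of the paper}
Fix $0<\gamma_1<\gamma_2$. We make the following assumptions.
\begin{itemize}
\item \textbf{Opacity.} It is measurable in $\nu$ and Lipschitz in $T$. There are $\Lambda,p>0$ such that, for $T\in[\gamma_1,\gamma_2]$,
\begin{equation}\label{eq:K}
\Lambda^{-1}(1+\nu)^{-p}\le\kappa\le\Lambda\nu^{-2}(1+\nu)^p,\qquad|\partial_T\kappa|\le\Lambda\kappa.
\end{equation}
Outside $[\gamma_1,\gamma_2]$ we extend $\kappa$ as a constant in $T$. Kramers' law $\kappa=T^{-1/2}\nu^{-3}(1-e^{-\nu/T})$ satisfies \eqref{eq:K}.
\item \textbf{Data.} They are measurable, $T_b$ is of class $C^2$, and
\[
\gamma_1\le T_{\e0},T_b\le\gamma_2,\qquad B(\gamma_1)\le\psi_{\e0},\psi_b\le B(\gamma_2).
\]
The initial energy $T_{\e0}+\br{\psi_{\e0}}$ converges weakly to a function $E_0$.
\end{itemize}
The \emph{brightness temperature} of an intensity $\psi$ is the number $\theta$ such that $B(\nu,\theta)=\psi$.

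\begin{definition}\label{def:lim}
Let $\oT$ and $\Theta$ be measurable with values in $[\gamma_1,\gamma_2]$. We say that $\oT$ solves \eqref{eq:ross} with boundary value $\Theta$ if
\begin{equation}\label{eq:weak}
\mathcal R(\varphi):=\iint\big(E(\oT)\partial_t\varphi+K(\oT)\Delta\varphi\big)+\int_\Omega E_0\varphi(0)=\iint_{\pO}K(\Theta)\partial_n\varphi
\end{equation}
for every $\varphi\in C_c^\infty([0,\infty)\times\overline\Omega)$ that vanishes on $\pO$.
\end{definition}

\begin{theorem}\label{thm:main}
Under the assumptions above, the following statements hold.
\begin{enumerate}
\item \textbf{Existence.} Problem \eqref{eq:T}--\eqref{eq:bc} has a unique global weak solution whose temperature and brightness temperature lie in $[\gamma_1,\gamma_2]$.
\item \textbf{Rosseland equation.} Every sequence $\e\to0$ has a subsequence along which $T_\e\to\oT$ and $\psi_\e\to B(\oT)$ strongly in $L^1$ on bounded time intervals. The limit is the unique solution of \eqref{eq:ross} with some boundary value $\Theta$.
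\item \textbf{Milne boundary condition.} There is $\delta_0>0$, depending only on $\gamma_1,\gamma_2,\Lambda,p,k,\alpha$, with the following property. Suppose that $\psi_b$ is continuous in $(t,x)$ for each $(\beta,\nu)$. Suppose also that, for each $(t,x)$, the value $T_b(t,x)$ and all brightness temperatures of $\psi_b(t,x,\cdot,\cdot)$ lie in an interval $I(t,x)\subset[\gamma_1,\gamma_2]$ of length at most $\delta_0$. Then, for $t>0$, \eqref{eq:milne} has a unique solution with temperature and brightness temperature in $I(t,x)$, the whole family $(T_\e,\psi_\e)$ converges, and $\Theta=T_\infty$.
\end{enumerate}
\end{theorem}

Part (3) restricts neither the initial data nor the variation of the boundary data in $(t,x)$. For a black body at the boundary, $\psi_b=B(T_b)$, it gives $\Theta=T_b$. Our second result shows that the smallness of $I(t,x)$ cannot be dropped. Let
\[
\mathcal X=\{T_0\in L^1(\Omega):\tfrac12\le T_0\le6\},
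\]
which is a complete metric space for the $L^1$ distance.

\begin{theorem}\label{thm:counter}
Let $\alpha=1$, and let $k\ge0$ and $\Omega$ be arbitrary. There exist
\begin{itemize}
\item a smooth opacity, bounded above and below by positive constants, nondecreasing in $T$, and constant except when $T>2$ and $\nu$ lies in a short interval;
\item admissible boundary data $T_b=1$ and $\psi_b=\psi_b(\nu)$, with $\psi_b$ smooth and $\int\psi_b\,d\nu=1$,
\end{itemize}
such that the following holds for the initial data $T_{\e0}=T_0\in\mathcal X$, $\psi_{\e0}=B(\frac12)$.
\begin{enumerate}
\item \textbf{Memory.} If $T_0\le1$ near $\pO$, every limit has $\Theta\ge0.99$ a.e.\ on $(0,\infty)\times\pO$. If $T_0=6$ near $\pO$, every limit has $\Theta\le0.95$ a.e.\ on $(0,\infty)\times\pO$.
\item \textbf{Non-convergence.} For $T_0$ in a dense $G_\delta$ subset of $\mathcal X$, the family $T_\e$ has no limit as $\e\to0$, even in the sense of distributions, on any cylinder $(0,\tau)\times\Omega$.
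\end{enumerate}
\end{theorem}

Thus no rule, local or nonlocal, determines the boundary value from the boundary data alone. The data in Theorem~\ref{thm:counter} do not depend on $\e$. Moreover, as long as $T_\e\le2$, the example is a grey system with constant opacity whose boundary data are well prepared in the sense of \cite{GHM1}.

For $k=0$, the classical theory relies on accretivity. If $\kappa$ is nonincreasing and $\kappa B$ is nondecreasing in $T$, the system generates an $L^1$ contraction \cite{Me,GP}, and the Rosseland limit was obtained in this framework in \cite{BGP}. Kramers' law is excluded, since $\kappa B$ is then a multiple of $T^{-1/2}e^{-\nu/T}$, which decreases for $T>2\nu$. Bardos, Golse, Perthame and Sentis \cite{BGPS} removed monotonicity for a scalar grey equation with a constant boundary datum. Golse and Salvarani \cite{GS} treated opacities that do not depend on the frequency, again without a boundary layer. The Milne problem was solved in \cite{Go} for opacities of product form, and stationary solutions for such opacities were constructed in \cite{DJV}. Formal expansions can be found in \cite{LPB,KS,DV}.

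For $k>0$ and constant opacity, the limit was studied in \cite{KSc} and proved for weak solutions with well-prepared data in \cite{GHM1}. Steady problems with boundary layers were then treated under a spectral assumption on the Milne solution \cite{GHM2,GHM3,GHM4}. Boundary layers for linear transport are much better understood; see \cite{BLP,BSS} and, for curved boundaries and corners, \cite{WG,GW,Ou,OW}. To our knowledge, the time-dependent limit had not been justified for non-accretive opacities depending on both $\nu$ and $T$, even with well-prepared data, and no example of non-convergence was known. We do not treat vanishing temperatures, which \cite{BGPS} allows, and we give no rate of convergence. We also leave open whether Theorem~\ref{thm:main}(3) holds for large boundary data in the particular case of Kramers' law.

The main tool is a nonlinear version of the classical $K$-integral \cite{Ch}. We take the second moment of $G(\nu,\theta)$, with the opacity evaluated at the brightness temperature. This expresses the flux as $-\nabla K(T_\e)$ up to derivatives of small terms and an error that is quadratic in the distance from equilibrium. Together with a local entropy estimate, it shows that nothing happens between the scales $\e$ and $1$. Only the average state of the boundary layer has to be identified, so we never differentiate the Milne solution in $\beta$ or along the boundary. The use of compactness by compensation and Young measures, and of a relative entropy, follows \cite{GHM1}. The Hardy inequality \eqref{eq:hardy} plays the role of the spectral assumption of \cite{GHM2}. The mechanism behind Theorem~\ref{thm:counter} is known in nonlinear optics as bistability by increasing absorption \cite{Gi}. A thin hot skin absorbs the incoming line, stays hot, and radiates much of the energy back out.

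Sections~\ref{sec:ex}, \ref{sec:lim} and \ref{sec:rel} prove the three parts of Theorem~\ref{thm:main}. Section~\ref{sec:counter} proves Theorem~\ref{thm:counter}. The appendices contain properties of the Planck function and the div-curl lemma.

\medskip
{\bf Notations:} We write $d(x)=\operatorname{dist}(x,\pO)$. The symbols $\iint$ and $\iint_{\pO}$ denote integrals in time and over $\Omega$ or $\pO$. We often drop the index $\e$. We put $\kappa_0(\nu)=\kappa(\nu,\gamma_1)$, which is comparable to $\kappa(\nu,T)$, and $\omega(\nu)=\nu^2e^{-\nu/(4\gamma_2)}$. By \eqref{eq:K} and Lemma~\ref{lm:planck},
\begin{equation}\label{eq:omega}
B+B'+B''\le C\omega\ \text{ on }[\gamma_1/2,2\gamma_2],\qquad\int_0^\infty(\kappa_0+\kappa_0^{-m})\,\omega\,d\nu<\infty\quad(m\ge0).
\end{equation}
The relative entropy of radiation is
\[
h(\theta,\tth)=\int_{\tth}^\theta(s-\tth)B'(s)\,ds\ \ge0.
\]
Its derivative with respect to $\psi=B(\theta)$ is $\theta-\tth$.

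\section{Global existence of weak solutions}\label{sec:ex}

Let $T^*$ be measurable with values in $[\gamma_1,\gamma_2]$, and replace $T_\e$ by $T^*$ in \eqref{eq:psi}. This linear problem is solved by integration along characteristics, each reflection contributing a factor $1-\alpha<1$. Its solution $\psi[T^*]$ obeys the maximum principle, so its brightness temperature lies in $[\gamma_1,\gamma_2]$. It has traces on $\Sigma_\pm$, and the chain rule and Green's formula hold for each $\nu$ \cite[Chapter XXI]{DL}.

Given $\psi=\psi[T^*]$, let $T=\mathcal T(T^*)$ be the mild solution of the scalar equation
\begin{equation}\label{eq:scalar}
\e^2(\partial_t-k\Delta)T=F(t,x,T):=\br{\kappa(T)(\psi-B(T))}
\end{equation}
with data $T_{\e0}$ and $T_b$. By \eqref{eq:omega}, $F$ is bounded and Lipschitz in $T\in[\gamma_1,\gamma_2]$. Since $F(\gamma_1)\ge0\ge F(\gamma_2)$, the solution takes values in $[\gamma_1,\gamma_2]$.

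\begin{definition}
A weak solution of \eqref{eq:T}--\eqref{eq:bc} is a pair $(T,\psi[T])$ with $\mathcal T(T)=T$.
\end{definition}

\begin{theorem}\label{thm:ex}
For each $\e>0$ there is a unique weak solution. For every $\tau>0$, the map $T_{\e0}\mapsto T_\e$ is continuous from $L^1(\Omega)$ to $L^1((0,\tau)\times\Omega)$. Every nonempty closed set that is invariant under $\mathcal T$ contains $T_\e$.
\end{theorem}

\begin{proof}
The difference $\phi=\psi[T_1^*]-\psi[T_2^*]$ satisfies
\[
|(\e^2\partial_t+\e\beta\cdot\nabla+\kappa(T_1^*))\phi|\le C\kappa_0\omega|T_1^*-T_2^*|.
\]
Multiply by the sign of $\phi$. The net outgoing flux of $|\phi|$ is nonnegative, so
\[
\int_0^t\!\!\int_\Omega\br{\kappa_0|\phi|}\le C\int_0^t\|T_1^*-T_2^*\|_{L^1}.
\]
The $L^1$ estimate for \eqref{eq:scalar} and Gronwall's lemma give, for $t\le\tau$,
\[
\|(T_1-T_2)(t)\|_{L^1}\le C_{\e,\tau}\Big(\|(T_1-T_2)(0)\|_{L^1}+\int_0^t\|T_1^*-T_2^*\|_{L^1}\Big).
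\]
Hence $\mathcal T$ is a contraction for the norm $\int_0^\tau e^{-\lambda t}\|\cdot\|_{L^1}dt$ when $\lambda$ is large. All the assertions follow.
\end{proof}

If $k>0$, then $T_\e$ belongs to $W^{2,1}_q$ up to the boundary for $t>0$ and all $q<\infty$. Apply the local parabolic estimates \cite[Chapter IV]{LSU} in the variables $t/\e^2$ and $x/(\e\sqrt k)$. For small $\e$ this gives
\begin{equation}\label{eq:grad}
\e\sqrt k\,|\nabla T_\e|\le C\big(\|F\|_\infty+\|T_\e\|_\infty+\|T_b\|_{C^2}\big)\qquad\text{for }\e^2\le t\le\tau,
\end{equation}
where the norms are taken over $[0,\tau]$ and $C$ is independent of $\e$ and $k$.

\section{Passage to the limit by compensated compactness}\label{sec:lim}

\subsection{The local entropy estimate}
Let $\theta$ be the brightness temperature of $\psi$, and set
\[
S=\kappa(T)(\psi-B(T)),\qquad D=\br{S(\theta-T)}+k\e^2|\nabla T|^2\ge0.
\]
We have $|\psi-B(T)|^2\le C\omega\,(\theta-T)(\psi-B(T))$ and $0\le(\theta-T)(\psi-B(T))\le C\omega$. H\"older's inequality and \eqref{eq:omega} therefore give, for every $\lambda\in(0,1)$,
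\begin{equation}\label{eq:D}
\br{(1+\kappa_0^{-1})|\psi-B(T)|}\le C\sqrt D,\qquad\br{(\theta-T)(\psi-B(T))}\le C_\lambda D^\lambda.
\end{equation}

\begin{lemma}\label{lm:cacc}
For every Lipschitz function $\chi\ge0$ with compact support in $[0,\infty)\times\Omega$,
\begin{equation}\label{eq:cacc}
\iint\chi^2D\le C\e^2\Big(\int_\Omega\chi^2(0)+\iint\big(|\partial_t\chi^2|+|\nabla\chi|^2\big)\Big).
\end{equation}
In particular,
\begin{equation}\label{eq:cacc2}
\int_0^\tau\!\!\int_{\{d>r\}}D\le C_\tau\,\e^2/r\qquad\text{for all }r>0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $c\in[\gamma_1,\gamma_2]$. Multiplying \eqref{eq:T} by $T-c$ and \eqref{eq:psi} by $\theta-c$, we obtain
\begin{equation}\label{eq:ent}
\e^2\partial_t\Big(\frac{(T-c)^2}2+\br{h(\theta,c)}\Big)+\e\dv\Big(\br{\beta h(\theta,c)}-k\e(T-c)\nabla T\Big)+D=0.
\end{equation}
Since $h(T,c)$ is independent of $\beta$, we have $|\br{\beta h(\theta,c)}|\le C\br{|\psi-B(T)|}$. Thus the flux in \eqref{eq:ent} is bounded by $C\sqrt D$. Testing with $\chi^2$ and using Young's inequality gives \eqref{eq:cacc}. For \eqref{eq:cacc2}, take the product of a cut-off in time and $\min\{1,(2d/r-1)_+\}$.
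\end{proof}

\subsection{The second moment identity}

\begin{lemma}\label{lm:flux}
Let $g=G(\nu,\theta)$ and $q=\big(\kappa(T)/\kappa(\theta)-1\big)(\psi-B(T))$. Then
\begin{equation}\label{eq:mom}
\e^{-1}\br{\beta\psi}=-\e\partial_t\br{\beta g}-\dv\br{\beta\otimes\beta\,g}-\e^{-1}\br{\beta q}.
\end{equation}
Consequently,
\begin{equation}\label{eq:flux}
j_\e=-\nabla K(T)-\e\partial_tr_1-\dv r_2-r_3,
\end{equation}
where $|r_1|+|r_2|\le C\min\{1,\sqrt D\}$ and $|r_3|\le C\e^{-1}D^{2/3}$.
\end{lemma}

\begin{proof}
We have $\partial g/\partial\psi=1/\kappa(\theta)$. Hence
\[
(\e^2\partial_t+\e\beta\cdot\nabla)g=-(\psi-B(T))-q.
\]
Multiplying by $\beta/\e$ and integrating gives \eqref{eq:mom}. Now set
\[
r_1=\br{\beta(g-G(T))},\qquad r_2=\br{\beta\otimes\beta\,(g-G(T))},\qquad r_3=\e^{-1}\br{\beta q}.
\]
Since $|g-G(T)|\le C\kappa_0^{-1}|\psi-B(T)|$ and $|q|\le C(\theta-T)(\psi-B(T))$, the bounds follow from \eqref{eq:D}.
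\end{proof}

\subsection{The limit and its boundary value}
Fix a smooth function $\zeta$ that vanishes on $(-\infty,1]$ and such that $\zeta''$ is a probability density supported in $[1,2]$. For $R\ge1$ and $x\in\pO$ define
\[
A_{\e,R}(t,x)=\int_1^2\zeta''(s)\,K\big(T_\e(t,x-R\e s\,n(x))\big)\,ds.
\]

\begin{theorem}\label{thm:lim}
Part (2) of Theorem~\ref{thm:main} holds. Moreover, along a convergent subsequence,
\begin{equation}\label{eq:trace}
\limsup_{\e\to0}\Big|\iint_{\pO}\big(A_{\e,R}-K(\Theta)\big)f\Big|\le C_fR^{-1/3}
\end{equation}
for all $f\in C_c^\infty([0,\infty)\times\pO)$ and $R\ge1$.
\end{theorem}

\begin{proof}
\textbf{Strong convergence.} Let $Q$ be a ball compactly contained in $(0,\infty)\times\Omega$, so that $\int_QD\le C\e^2$. The field $(E_\e,j_\e)$ is divergence free and bounded in $L^2(Q)$, because $|j_\e|\le C\e^{-1}\sqrt D$. Also $E_\e-E(T_\e)\to0$ in $L^2(Q)$.

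The curl of the field $(K(T_\e),0,0,0)$ has components $\nabla K(T_\e)$. By \eqref{eq:flux}, it is precompact in $H^{-1}(Q)$. Indeed, $j_\e$ is bounded in $L^2$, the terms $r_1,r_2$ tend to zero in $L^2$, and $\|r_3\|_{L^{3/2}}\le C\e^{1/3}$, while $L^{3/2}(Q)\subset H^{-1}(Q)$ in dimension four. By Lemma~\ref{lm:dc}, along a subsequence the weak limit of $E(T_\e)K(T_\e)$ is the product of the weak limits. The Young measure $\mathfrak m$ of $T_\e$ thus satisfies, at almost every point,
\[
\int\!\!\int\big(E(a)-E(b)\big)\big(K(a)-K(b)\big)\,d\mathfrak m(a)\,d\mathfrak m(b)=0.
\]
As $E$ and $K$ are strictly increasing, $\mathfrak m$ is a Dirac mass. By boundedness, $T_\e\to\oT$ in $L^1((0,\tau)\times\Omega)$ for every $\tau$. The convergence of $\psi_\e$ follows from \eqref{eq:D} and \eqref{eq:cacc2}.

\textbf{The equation and the boundary value.} Let $\tilde d$ be smooth, positive in $\Omega$ and equal to $d$ near $\pO$. A test function in Definition~\ref{def:lim} can be written $\varphi=\tilde d\varphi_1$, where $\varphi_1$ is smooth and equals $-\partial_n\varphi$ on $\pO$. Put $\varphi^\e=R\e\,\zeta(\tilde d/R\e)\varphi_1$. This function vanishes for $d\le R\e$, and $\nabla\varphi^\e$ and $\partial_t\nabla\varphi^\e$ are bounded. Furthermore,
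\[
\nabla^2\varphi^\e=\frac1{R\e}\,\zeta''\Big(\frac d{R\e}\Big)\varphi_1\nabla d\otimes\nabla d+Y^\e,
\]
where $Y^\e$ is bounded and converges pointwise to $\nabla^2\varphi$. Test \eqref{eq:cons} with $\varphi^\e$ and use \eqref{eq:flux}:
\[
\iint\big(E_\e\partial_t\varphi^\e+K(T_\e)\Delta\varphi^\e\big)+\int_\Omega E_\e(0)\varphi^\e(0)=\iint\big(r_3\cdot\nabla\varphi^\e-r_2:\nabla^2\varphi^\e\big)+O(\e).
\]
The left side equals $\mathcal R(\varphi)-\iint_{\pO}A_{\e,R}\partial_n\varphi+o(1)$. On the right, $\iint r_2:Y^\e\to0$. By \eqref{eq:cacc2}, the rest of the term containing $r_2$ is at most
\[
\frac C{R\e}\iint_{\{R\e<d<2R\e\}}\sqrt D\le\frac C{R\e}\Big(\frac\e R\Big)^{1/2}(R\e)^{1/2}=\frac CR.
\]
For $r_3$ we use the shells $\{r<d<2r\}$ with $r=2^iR\e$, $i\ge0$, and H\"older's inequality:
\[
\iint|r_3||\nabla\varphi^\e|\le\frac C\e\sum_r\Big(\frac{\e^2}r\Big)^{2/3}r^{1/3}\le CR^{-1/3}.
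\]
Therefore
\[
\limsup_{\e\to0}\Big|\mathcal R(\varphi)-\iint_{\pO}A_{\e,R}\partial_n\varphi\Big|\le C_\varphi R^{-1/3}.
\]
The functions $A_{\e,R}$ take values in $[K(\gamma_1),K(\gamma_2)]$. Take weak-$*$ limits along subsequences, first as $\e\to0$ and then as $R\to\infty$, and call the result $K(\Theta)$. This gives \eqref{eq:weak}. It also gives \eqref{eq:trace}, since every $f$ is of the form $\partial_n\varphi$.

\textbf{Uniqueness for the limit problem.} We use the classical $H^{-1}$ argument. Let $\oT_1,\oT_2$ have the same data $E_0,\Theta$. Let $U(t)\in H^2\cap H_0^1$ solve $-\Delta U=E(\oT_1)-E(\oT_2)$. Then \eqref{eq:weak} gives $U(t)=-\int_0^t(K(\oT_1)-K(\oT_2))$. Hence
\[
\frac12\|\nabla U(t)\|_{L^2}^2+\int_0^t\!\!\int_\Omega\big(E(\oT_1)-E(\oT_2)\big)\big(K(\oT_1)-K(\oT_2)\big)=0,
\]
and $\oT_1=\oT_2$.
\end{proof}

\begin{rem}
This section does not use \eqref{eq:bc}. Theorem~\ref{thm:lim} therefore applies to any family of solutions whose temperatures and brightness temperatures lie in $[\gamma_1,\gamma_2]$, whatever the boundary conditions.
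\end{rem}

\section{The boundary condition and the relative entropy method}\label{sec:rel}

In this section we fix $t_0>0$ and $x_0\in\pO$, and we denote by $\delta$ the length of $I=I(t_0,x_0)$. Constants are independent of $\delta$ and $(t_0,x_0)$.

\subsection{The Milne problem}
For a solution of \eqref{eq:milne} with brightness temperature $\tth$, put
\[
w=\tth-\tT,\qquad\tD=\br{\tS w}+k(\tT')^2,\qquad W(\eta)=\br{(1+\kappa_0)\,\omega\,|w|}.
\]

\begin{lemma}\label{lm:milne}
If $\delta$ is small, \eqref{eq:milne} has a solution with $\tT,\tth\in I$. For every such solution, $\tT$ is uniformly continuous and has a limit $T_\infty$ at infinity, and
\begin{equation}\label{eq:W}
\sup W+\int_0^\infty(1+\eta)^4W\,d\eta\le C\delta^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Existence.} Given $T^*$ with values in $I$, solve the linear transport equation. For $\mu<0$ we integrate from infinity, and for $\mu>0$ we integrate from the boundary. The solution has brightness temperature in $I$, and
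\[
|\psi(\eta)-\psi(\eta')|\le C\omega\min\{1,\kappa_0|\eta-\eta'|/|\mu|\}.
\]
Thus $F(\eta,T)=\br{\kappa(T)(\psi(\eta)-B(T))}$ has a modulus of continuity in $\eta$ that is independent of $T^*$. Moreover $F(\eta,\min I)\ge0\ge F(\eta,\max I)$, and on $I$,
\[
\partial_TF\le C\delta-\br{\kappa B'}\le-c<0.
\]
Hence $-kT''=F(\eta,T)$, with $T(0)=T_b$ if $k>0$, has exactly one solution with values in $I$. Its modulus of continuity is independent of $T^*$. The map $T^*\mapsto T$ is continuous and compact on $C([0,\infty);I)$ for locally uniform convergence. The Schauder--Tychonoff theorem gives a fixed point. The same argument shows that every solution with values in $I$ is uniformly continuous.

\textbf{Decay.} We adapt the energy method for half-space problems; compare \cite{BSS}. The flux $\tilde\jmath=\br{\mu\tp}-k\tT'$ is constant, and $|\tilde\jmath|\le C\tD^{1/2}$. The entropy flux
\[
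\Phi=\br{\mu h(\tth,c)}-k(\tT-c)\tT'
\]
is bounded and satisfies $\Phi'=-\tD$. Thus $\tD$ is integrable and $\tilde\jmath=0$. Since $\partial_c\Phi=-\tilde\jmath$, the function $\Phi$ does not depend on $c$. Choosing $c=\tT(\eta)$ and using \eqref{eq:D}, we find
\[
|\Phi|\le\br{w(\tp-B(\tT))}\le C_\lambda\min\{1,\tD^\lambda\}\qquad(0<\lambda<1).
\]
It follows that $\Phi(\infty)=0$ and $\Phi'\le-c_\lambda\Phi^{1/\lambda}$. Consequently
\begin{equation}\label{eq:decay}
\int_\eta^\infty\tD=\Phi(\eta)\le C_m(1+\eta)^{-m}\qquad\text{for every }m.
\end{equation}
Next, $\tD\ge c\br{\kappa_0\nu^2e^{-\nu/\gamma_1}w^2}$ by Lemma~\ref{lm:planck}. H\"older's inequality gives $W\le C\tD^{\lambda'}$ with $\lambda'=\gamma_1/(8\gamma_2)$. Since also $W\le C\delta$, we have $W\le C\delta^{1/2}\tD^{\lambda'/2}$, and \eqref{eq:W} follows from \eqref{eq:decay}.

Finally, let $P=\br{\mu^2G(\tth)}+k\tT$. As in Lemma~\ref{lm:flux}, $|P'+\tilde\jmath|\le C\tD^{2/3}$ and $|P-K(\tT)|\le C\tD^{1/2}$. Both right sides are integrable. So $P$ has a limit, and by uniform continuity $K(\tT)$ has the same limit.
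\end{proof}

\subsection{The relative entropy inequality}
We use the variables $s=(t-t_0)/\e^2$ and $y=(x-x_0)/\e$, in which the system has $\e=1$. Let $(T,\psi)$ be any solution, and let $(\tT,\tp)$ be a solution from Lemma~\ref{lm:milne}, regarded as a stationary planar solution. Set
\[
u=T-\tT,\qquad\theta^*=\tth+u=T+w,\qquad\psi^*=B(\theta^*),\qquad\mathcal D=\br{\kappa(T)h(\theta,\theta^*)}.
\]
We assume $\delta\le\gamma_1/2$, so that $\theta^*\in[\gamma_1/2,2\gamma_2]$. Note that $u$ need not be small.

\begin{lemma}\label{lm:rel}
If $\delta$ is small, then
\begin{equation}\label{eq:rel}
\partial_s\Big(\frac{u^2}2+\br{h(\theta,\tth)}\Big)+\dv\big(\br{\beta h(\theta,\tth)}-ku\nabla u\big)+k|\nabla u|^2+\frac12\mathcal D\le CWu^2,
\end{equation}
and $|\br{\beta h(\theta,\tth)}|\le C(\sqrt{\mathcal D}+W)$.
\end{lemma}

\begin{proof}
Let $\sigma(\theta,T)=(B(\theta)-B(T))/B'(\theta)$, so that
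\begin{equation}\label{eq:theta}
(\partial_s+\beta\cdot\nabla)\theta=-\kappa(T)\sigma(\theta,T).
\end{equation}
Write $\tilde\sigma=\sigma(\tth,\tT)$ and $\sigma^*=\sigma(\theta^*,T)$. By the chain rule, the first three terms of \eqref{eq:rel} add up to $\br\Pi$, where
\[
\Pi=-(\theta-\theta^*)S+\kappa(\tT)\tilde\sigma\,\big(\psi-\tp-B'(\tth)u\big).
\]
We split $\Pi=\Pi_1+\Pi_2+\Pi_3$, with
\begin{align*}
\Pi_1&=-\kappa(T)\big[(\theta-\theta^*)(\psi-B(T))-\sigma^*(\psi-\psi^*)\big],\\
\Pi_2&=\big(\kappa(\tT)\tilde\sigma-\kappa(T)\sigma^*\big)(\psi-\psi^*),\\
\Pi_3&=\kappa(\tT)\tilde\sigma\,\big(\psi^*-\tp-B'(\tth)u\big).
\end{align*}
Differentiating in $\theta$ shows that the bracket in $\Pi_1$ equals
\[
\int_{\theta^*}^\theta B'(a)\big[\sigma(a,T)-\sigma(\theta^*,T)+a-\theta^*\big]\,da.
\]
By Lemma~\ref{lm:planck}(ii), $\sigma(\cdot,T)$ is increasing. Hence $\Pi_1\le-\kappa(T)h(\theta,\theta^*)$ at every frequency.

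Next, $\sigma(T+w,T)=\int_0^wB'(T+r)/B'(T+w)\,dr$, with $|w|\le\delta$ and $0<B''/B'\le C\nu$. Therefore
\begin{equation}\label{eq:sigma}
|\tilde\sigma|\le e^{C\delta\nu}|w|,\qquad|\kappa(\tT)\tilde\sigma-\kappa(T)\sigma^*|\le C\kappa_0(1+\nu)e^{C\delta\nu}|w||u|.
\end{equation}
Lemma~\ref{lm:planck}(iii) gives $(\psi-\psi^*)^2\le2B'(2\gamma_2)h(\theta,\theta^*)$. By Young's inequality for $\Pi_2$ and Taylor's formula for $\Pi_3$,
\[
\Pi_2+\Pi_3\le\tfrac12\kappa(T)h(\theta,\theta^*)+C\kappa_0(1+\nu)^2e^{C\delta\nu}B'(2\gamma_2)|w|u^2.
\]
For small $\delta$ the last term is at most $C\kappa_0\omega|w|u^2$. This proves \eqref{eq:rel}.

For the flux, we have $|h(\theta,\tth)-h(\theta^*,\tth)|\le C|\psi-\psi^*|$ and $|h(\theta^*,\tth)-h(T,\tT)|\le C\omega|w|$. The function $h(T,\tT)$ is independent of $\beta$, and $\br{|\psi-\psi^*|}\le C\sqrt{\mathcal D}$.
\end{proof}

\subsection{Identification of the boundary value}
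Fix $L\ge1$. In $\{|y|\le10L\}$, the rescaled boundary is a graph over the tangent plane with height and slope $O_L(\e)$. We evaluate the Milne solution at $\eta=-y\cdot n(x_0)+C_L\e$, where $C_L$ is chosen so that $\eta\ge0$ in this part of the rescaled domain. Integrals in this subsection are taken over the rescaled domain, and $o(1)$ refers to $\e\to0$ with $L$ fixed.

\begin{lemma}\label{lm:layer}
There is $\delta_0>0$ such that, if $\delta\le\delta_0$, then for all $R,L\ge1$,
\begin{equation}\label{eq:layer}
\limsup_{\e\to0}\frac1{L^4}\iint_{\{|s|\le L^2,\ |y|\le2L,\ \eta\le3R\}}|T_\e-\tT(\eta)|^2\,dy\,ds\le\frac{C_R}L.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(s,y)=\chi_0(s/L^2,y/L)$. Here $\chi_0\ge0$ is smooth, equals $1$ on $\{|s|\le1,|y|\le2\}$ and is supported in $\{|s|<2,|y|<3\}$. We test \eqref{eq:rel} with $\chi^2$.

\textbf{Boundary terms.} If $k>0$, then $u=o(1)$ uniformly on the boundary, and $\nabla u$ is bounded by \eqref{eq:grad}. So the conductive boundary term is $o(1)$.

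Let $\mathcal B_\pm$ be the integral of $\chi^2|\beta\cdot n|h(\theta,\tth)$ over $\Sigma_\pm$, time and frequency. On $\Sigma_-$ put
\[
\psi^\sharp=\alpha\psi_b(t,x,\beta)+(1-\alpha)\tp(\eta,\beta').
\]
The function $\psi_b$ is continuous in $(t,x)$. The function $\tp$ is continuous in $\eta$ for $\mu>0$, and in $(\eta,\beta)$ for $\mu<0$. Hence $\tp-\psi^\sharp\to0$ for almost every $(\beta,\nu)$. By dominated convergence, replacing $\tp$ by $\psi^\sharp$ changes $\mathcal B_-$ by $o(1)$. The joint convexity in Lemma~\ref{lm:planck}(iii) and \eqref{eq:bc} now give $\mathcal B_-\le(1-\alpha)\mathcal B_++o(1)$. In particular,
\[
\mathcal B_+-\mathcal B_-\ge\alpha\mathcal B_--o(1).
\]

\textbf{Cut-off terms.} By \eqref{eq:W},
\[
\iint\big(|\partial_s\chi^2|+|\nabla\chi|^2+\chi|\nabla\chi|W\big)\le CL^3.
\]
Using the flux bound in Lemma~\ref{lm:rel} and Young's inequality, we obtain
\begin{equation}\label{eq:box}
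\iint\chi^2\mathcal D+\mathcal B_-\le C\iint\chi^2Wu^2+CL^3+o(1).
\end{equation}

\textbf{A Hardy inequality.} We claim that, for every weight $Z(\eta)\ge0$,
\begin{equation}\label{eq:hardy}
\iint\chi^2Zu^2\le C\Big(\sup Z+\int_0^\infty(1+\eta)^4Z\,d\eta\Big)\Big(\iint\chi^2\mathcal D+\mathcal B_-+L^2\Big).
\end{equation}
Consider the set $\mathcal S$ of those $(\beta,\nu)$ for which $\mu\ge\frac12$, $1\le\nu\le2$ and $\int_0^\infty|w|\,d\eta\le1$. By \eqref{eq:W} and Chebyshev's inequality, $|\mathcal S|\ge\pi/2$ if $\delta$ is small.

Fix $(\beta,\nu)\in\mathcal S$, and put $v=\theta-\tth$ and $z=\theta-\theta^*$. Then $u=v-z$, and
\[
v^2\le Ch(\theta,\tth),\qquad z^2\le C\kappa(T)h(\theta,\theta^*).
\]
Each point of the support of $\chi$ is reached by a characteristic that starts on the boundary and has length $r\le2\eta$. Along it, \eqref{eq:theta} and \eqref{eq:sigma} give
\[
|dv/dr|\le C|z|+C|w||u|\le C|z|+C|w||v|.
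\]
Since $\int|w|\,dr\le2$, Gronwall's lemma yields $|v(r)|\le C(|v(0)|+\int_0^r|z|)$. The function $\chi$ is $C/L$-Lipschitz and $v,z$ are bounded, so
\[
(\chi v)^2(r)\le C\Big((\chi v)^2(0)+r\int_0^r(\chi z)^2+\frac{(1+r)^4}{L^2}\Big).
\]
Multiply by $Z$ and integrate in $r$. Then integrate over the starting points and times, with the weight $|\beta\cdot n|$; the relevant ones form a set of measure at most $CL^4$. Finally integrate over $\mathcal S$ and use $u^2\le2v^2+2z^2$. This proves \eqref{eq:hardy}.

\textbf{Conclusion.} Take $Z=W$. By \eqref{eq:W}, the first term on the right of \eqref{eq:box} can be absorbed when $\delta\le\delta_0$. Thus the left side of \eqref{eq:box} is at most $CL^3+o(1)$. Now \eqref{eq:hardy} with $Z=\mathbf 1_{[0,3R]}$ gives \eqref{eq:layer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Estimate \eqref{eq:layer} holds for every Milne solution with values in $I$. Applying it to two of them and letting $L\to\infty$ shows that they coincide.

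Let $m_R(t_0,x_0)=\int\zeta''(s)K(\tT(Rs))\,ds$. Let $M_{\e,L}(t_0,x_0)$ be the average of $A_{\e,R}$ over $\{|t-t_0|<\e^2L^2,\ x\in\pO,\ |x-x_0|<\e L\}$. For $L\ge2R$, \eqref{eq:layer} gives
\[
\limsup_{\e\to0}|M_{\e,L}-m_R|\le C_RL^{-1/2}\qquad\text{at every point of }(0,\infty)\times\pO.
\]
In particular $m_R$ is measurable. If $f\in C_c^\infty((0,\infty)\times\pO)$, Fubini's theorem shows that $\iint_{\pO}(A_{\e,R}-M_{\e,L})f\to0$. By Fatou's lemma, and then letting $L\to\infty$, we get $\iint_{\pO}(A_{\e,R}-m_R)f\to0$. So \eqref{eq:trace} gives, for any subsequential limit,
\[
\Big|\iint_{\pO}(m_R-K(\Theta))f\Big|\le C_fR^{-1/3}.
\]
As $R\to\infty$, $m_R\to K(T_\infty)$ pointwise and boundedly. Hence $\Theta=T_\infty$. The limit problem has a unique solution, so the whole family converges.
\end{proof}

\section{Non-existence of the diffusive limit}\label{sec:counter}

\subsection{The example}
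A pair $(T,\psi)$ solves the system with parameters $(\lambda\kappa,k,\e)$ if and only if $(T,\psi)(\lambda t,x)$ solves it with parameters $(\kappa,\lambda k,\e/\lambda)$. It is therefore enough to find one opacity that works for all sufficiently small $k\ge0$.

Let $N=(1,1+\ell)$. Let $\rho(\nu)$ be a smooth probability density, and let $\chi_N\in C_c^\infty(N;[0,1])$ equal $1$ on its support. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ for $T\le2$ and $\vartheta=1$ for $T\ge3$. Define
\[
\kappa(\nu,T)=1+(M-1)\chi_N(\nu)\vartheta(T),\qquad\psi_b=B(\nu,\tfrac12)+\tfrac{15}{16}\rho(\nu),\qquad T_b=1.
\]
We take $\gamma_1=\frac12$, and $\gamma_2$ so large that the data and the barriers below are admissible. For $T\le2$ we have $K(T)=kT+\frac{4\pi}3T^4$.

The parameters are chosen in the following order. First $M$ is large, then an auxiliary number $L$ is large, then $\ell$ and $k$ are small. Finally $\e\to0$. Constants $C_M$ and $O_M(\cdot)$ depend only on $M$ and $\Omega$. Throughout this section,
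\[
\eta=d(x)/\e,\qquad\eta_0=20/M.
\]

Split $\psi[T^*]=\psi^e+\psi^d$. The emitted part $\psi^e$ solves the transport equation with initial and boundary data $B(\frac12)$. The direct part $\psi^d$ solves it without emission, with zero initial data and inflow $\frac{15}{16}\rho$. Put
\[
\Psi=\int\psi\,d\nu,\qquad\Psi^e=\int\psi^e\,d\nu,\qquad J=\int\psi^d\,d\nu.
\]
Then
\begin{equation}\label{eq:J}
(\e^2\partial_t+\e\beta\cdot\nabla)J=-\big(1+(M-1)\vartheta(T^*)\big)J,\qquad0\le J\le e^{-\eta}.
\end{equation}
We shall use that $\int_NB'\,d\nu\le C\ell$ and $\int_NB\,d\nu\le C\ell T$ for all $T$, with an absolute constant $C$.

\subsection{Three barriers}
The first barrier gives a bound that is uniform in the width of the line.

\begin{lemma}\label{lm:upper}
There is $\gamma_*$, depending only on $M$, such that $T_\e\le\gamma_*$ and $\psi^e\le B(\gamma_*)$ for all $T_0\in\mathcal X$ and all small $\e$.
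\end{lemma}

\begin{proof}
The function $B_o(T)=\int_{\nu\notin N}B\,d\nu$ is convex, and $B_o'\ge\frac14$ for $T\ge\frac12$. Put
\[
A=\max\{6^4,48M\},\qquad V=e^{-\eta/2},\qquad\widehat T=B_o^{-1}(A(3-V)).
\]
Then $6\le\widehat T\le\widehat T_\infty:=B_o^{-1}(3A)\le\gamma_*$ for some $\gamma_*=\gamma_*(M)$. By Theorem~\ref{thm:ex}, it suffices to show that $T^*\le\widehat T$ implies $\mathcal T(T^*)\le\widehat T$.

The domain has exterior tangent balls of a fixed radius $r_0$. As $y$ ranges over their centers,
\[
V=\max_yv_y,\qquad v_y(x)=e^{-(|x-y|-r_0)/(2\e)}.
\]
For small $\e$ each $v_y$ is subharmonic in $\Omega$. Since $B_o^{-1}$ is concave and increasing, $\widehat T$ is superharmonic. With $\xi=\beta\cdot(x-y)/|x-y|$, let
\[
p_y=v_y\Big(\frac1{1-\xi/2}-\frac1{24}\Big).
\]
Then $p_y\le2$, and the angular mean of $p_y$ is $(\log3-\frac1{24})v_y\ge\frac{25}{24}v_y$. Moreover,
\[
\e\beta\cdot\nabla p_y+p_y=v_y\Big(1-\frac{1-\xi/2}{24}+O(\e)\Big)\le v_y\le V.
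\]
Outside $N$ the opacity is $1$. The maximum principle thus gives $\int_{\nu\notin N}\psi\,d\nu\le A(3-p_y)$ for every $y$. It also gives $\psi^e\le B(\widehat T_\infty)$. At each $x$ choose $y$ with $v_y(x)=V(x)$. The function $F$ in \eqref{eq:scalar} then satisfies
\[
\frac{F(\widehat T)}{4\pi}\le-\frac{AV}{24}+CM\ell(\widehat T_\infty-\widehat T)+Me^{-\eta}\le V\Big(-\frac A{24}+4CM\ell A+M\Big)\le0.
\]
So $\widehat T$ is a supersolution of \eqref{eq:scalar}.
\end{proof}

\begin{lemma}[Hot skin]\label{lm:hot}
If $T_0=6$ near $\pO$ and $\e$ is small, then $T_\e\ge3$ in $\{\eta_0\le\eta\le2\eta_0\}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $s=t/\e^2$ and $C_0=4\pi6^4+1$. Since $\psi\ge B(\frac12)$ and $M\ell$ is small, we have $F(\frac12)\ge0$, and $F(T)\ge-C_0$ for $T\in[\frac12,6]$.

Suppose that $\eta\le3\eta_0$, $s\ge9\eta_0$ and $\beta\cdot\nabla d\ge\frac12$. The backward characteristic then meets $\pO$ within a length $9\eta_0\e$. Hence $J\ge\frac{15}{16}e^{-9M\eta_0}=\frac{15}{16}e^{-180}$. With an absolute constant $c>0$, it follows that
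\begin{equation}\label{eq:heat}
F(T)\ge cM-C_0\qquad\text{for }3\le T\le6,\ \eta\le3\eta_0,\ s\ge9\eta_0.
\end{equation}

Fix a nondecreasing function $Y_0\in C^{1,1}(\mathbb R)$ such that $Y_0=0$ on $(-\infty,0]$, $Y_0(\xi)=C_0\xi^2$ where $0<Y_0\le\frac34$, and $Y_0=1$ on $[1,\infty)$. Let $C_1=\|Y_0''\|_\infty$. For $0<\sqrt k\le\eta_0$ put
\[
Y(\eta)=Y_0\big(\min\{\eta,3\eta_0-\eta\}/\sqrt k\big).
\]
For $k=0$, let $Y$ be the indicator function of $[\eta_0,2\eta_0]$. Define
\[
\underline T=\tfrac12+m(s)Y(\eta),\qquad m(s)=\max\{4,\,5-s/(9\eta_0)\}.
\]
This function lies below the initial and boundary data. We claim that $\e^2(\partial_t-k\Delta)\underline T\le F(\underline T)$. Where $Y=0$, this follows from $F(\frac12)\ge0$. Elsewhere the left side is $m'Y-kmY''+O(\e)$, and there are three cases.
\begin{itemize}
\item Where $0<Y<\frac34$, it is at most $-8C_0+O(\e)\le-C_0$.
\item Where $Y\ge\frac34$ and $s<9\eta_0$, it is at most $-M/240+5C_1+O(\e)\le-C_0$.
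\item Where $Y\ge\frac34$ and $s>9\eta_0$, it is at most $5C_1+1\le cM-C_0$. Here $3\le\underline T\le6$, so \eqref{eq:heat} applies.
\end{itemize}
The comparison principle for \eqref{eq:scalar} gives $T_\e\ge\underline T$.
\end{proof}

\begin{lemma}[Cold layer]\label{lm:cold}
Let $A_1=\gamma_*^4+1$. If $T_0\le1$ near $\pO$ and $\e$ is small, then for all $t\ge0$,
\[
T_\e\le2\ \text{ in }\{\eta\le L/A_1\},\qquad\Psi\le1+9A_1/L\ \text{ on }\Sigma_+\cup\Sigma_-.
\]
\end{lemma}

\begin{proof}
In the collar $\{\eta\le L\}$, with $\mu=\beta\cdot\nabla d$, define
\[
U=1+\frac{5A_1}L+A_1\Big(\frac{3\eta}L-\frac{\eta^2}{L^2}\Big),\qquad\widehat\Psi=U-\mu U'+\mu^2U''+\frac{A_1}{3L^2}.
\]
If $L\ge5A_1$, then $U^{1/4}\le2$ for $\eta\le L/A_1$. We show that $\mathcal T$ preserves the pair of conditions $T^*\le\widehat T$ in $\Omega$ and $T^*\le U^{1/4}$ in the collar. The first was treated in Lemma~\ref{lm:upper}, and it gives $\Psi\le A_1$.

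Put $X(T)=\int(\kappa(T)-1)(\psi-B(T))\,d\nu$. For $T=T^*$ and for $T=U^{1/4}$, we have in the collar
\[
|X(T)|\le\vartheta(T)(Me^{-\eta}+C_M\ell)\le Me^{-L/A_1}+C_M\ell\le\frac{A_1}{6L^2},
\]
by the choice of $L$ and then of $\ell$. Now
\[
(\e^2\partial_t+\e\beta\cdot\nabla+1)\Psi=(T^*)^4-X(T^*),\qquad(\e\beta\cdot\nabla+1)\widehat\Psi=U+\frac{A_1}{3L^2}+O(\e).
\]
Moreover $\widehat\Psi\ge1$ in the collar, and $\widehat\Psi\ge A_1$ at $\eta=L$. Hence $\Psi\le\widehat\Psi$. It follows that
\[
F(U^{1/4})=\int_{\mathbb S^2}\big(\Psi-U+X(U^{1/4})\big)\,d\beta\le4\pi\Big(\frac{U''}3+\frac{A_1}{2L^2}\Big)=-\frac{2\pi A_1}{3L^2}.
\]
Since $U^{1/4}$ is concave in $\eta$, we have $-k\e^2\Delta U^{1/4}\ge-O(\e)$. So $U^{1/4}$ is a supersolution of \eqref{eq:scalar} in the collar. It is at least $1$ everywhere, and at least $\gamma_*$ at $\eta=L$. This proves the invariance. Finally, $\widehat\Psi\le1+9A_1/L$ at $\eta=0$.
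\end{proof}

\subsection{A formula for the boundary value}
Let $f\in C_c^\infty((0,\infty)\times\pO)$ be nonnegative with integral $1$. Choose $\varphi\in C_c^\infty((0,\infty)\times\overline\Omega)$ with $\varphi=0$ and $\nabla\varphi=-fn$ on $\pO$. From now on $\mu=\beta\cdot n$.

\begin{lemma}\label{lm:formula}
Along any convergent subsequence, with boundary value $\Theta$,
\begin{align}
\iint_{\pO}K(\Theta)f={}&k+\iint_{\pO}f\int_{\mathbb S^2}\mu^2\Psi^e\,d\beta+\frac1\e\iint\int_{\mathbb S^2}J\,\beta\cdot\nabla\varphi\,d\beta\notag\\
&+O_M(\sqrt\ell)+o(1),\label{eq:formula}
\end{align}
and
\begin{equation}\label{eq:out}
\iint_{\pO}f\int_{\{\mu>0\}}\mu\Psi\,d\beta=\pi+O_M(\sqrt k)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $g^e,q^e,D^e$ be the quantities of Section~\ref{sec:lim} for the pair $(T_\e,\psi^e)$. Identity \eqref{eq:mom} holds for $\psi^e$. Test \eqref{eq:cons} with $\varphi$, insert \eqref{eq:mom}, and integrate by parts up to the boundary. Since $\psi^e\to B(\oT)$, we get
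\[
\mathcal R(\varphi)+k+\iint_{\pO}f\br{\mu^2g^e}+\frac1\e\iint\Big(\int_{\mathbb S^2}\beta J\,d\beta-\br{\beta q^e}\Big)\cdot\nabla\varphi=o(1).
\]
Here $\mathcal R(\varphi)=-\iint_{\pO}K(\Theta)f$. For $\nu\notin N$ we have $g^e=\psi^e$ and $q^e=0$. By Lemma~\ref{lm:upper},
\[
\br{|g^e-\psi^e|}\le C_M\ell,\qquad\br{|q^e|}\le C_M\min\{\ell,D^e\}.
\]

The pair $(T_\e,\psi^e)$ has temperatures in $[\frac12,\gamma_*]$. It solves the system with an additional source, bounded by $4\pi Me^{-\eta}$, in \eqref{eq:T}. Hence \eqref{eq:cacc} holds for $D^e$ with a constant $C_M$ and the additional term $C_M\iint\chi^2e^{-\eta}$. Choose a nonnegative $\chi_1\in C_c^\infty((0,\infty)\times\overline\Omega)$ with $\chi_1^2\ge|\nabla\varphi|$ and $\iint_{\pO}\chi_1^2\le2$. With $\chi=\chi_1\min\{1,(2\eta/R-1)_+\}$ we obtain
\[
\limsup_{\e\to0}\frac1\e\iint_{\{\eta>R\}}|\nabla\varphi|D^e\le\frac{C_M}R.
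\]
Therefore
\[
\limsup_{\e\to0}\frac1\e\iint\br{|q^e|}|\nabla\varphi|\le C_M(R\ell+R^{-1}).
\]
The choice $R=\ell^{-1/2}$ proves \eqref{eq:formula}.

For \eqref{eq:out}, test \eqref{eq:cons} with $\e$ times a smooth extension of $f$. The field $\e j_\e$ is bounded on its support and tends to zero in the interior. Hence
\[
\iint_{\pO}f\big(\br{\mu\psi}-k\e\partial_nT_\e\big)\to0.
\]
By \eqref{eq:grad} and Lemma~\ref{lm:upper}, $k\e|\partial_nT_\e|\le C_M\sqrt k$. Since $\Psi=1$ on $\Sigma_-$, the incoming flux is $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\textbf{Hot initial data.} Every ray that joins $\pO$ to a point with $\eta\ge2\eta_0$ spends a length at least $\eta_0\e$ in the skin of Lemma~\ref{lm:hot}. At such points \eqref{eq:J} gives $J\le e^{-\eta-(M-1)\eta_0}\le e^{-\eta-10}$. So the term containing $J$ in \eqref{eq:formula} is at most $4\pi(2\eta_0+e^{-10})+o(1)$.

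On $\Sigma_-$ we have $\Psi^e=\frac1{16}$, and on $\Sigma_+$ we have $\mu^2\Psi^e\le\mu\Psi$. By Lemma~\ref{lm:formula},
\[
\iint_{\pO}K(\Theta)f\le\frac\pi{24}+\pi+4\pi\Big(\frac{40}M+e^{-10}\Big)+C_M(\sqrt\ell+\sqrt k).
\]
We have $\frac{25}{24}<1.05$ and $\frac43(0.95)^4>1.08$. With our choice of parameters, the right side is therefore less than $K(0.95)$. Since $f$ is arbitrary, $\Theta\le0.95$ almost everywhere.

\textbf{Cold initial data.} By Lemma~\ref{lm:cold}, $\vartheta(T_\e)=0$ for $\eta\le L/A_1$. Testing \eqref{eq:J} with $\e^{-1}\beta\cdot\nabla\varphi$ gives
\[
\frac1\e\iint\int_{\mathbb S^2}J\,\beta\cdot\nabla\varphi\,d\beta=\iint_{\pO}f\int_{\mathbb S^2}\mu^2J\,d\beta+O_M(e^{-L/A_1})+o(1).
\]
Let $\Psi_*=1+9A_1/L$. On the boundary $\Psi\le\Psi_*$, so by \eqref{eq:out},
\[
\iint_{\pO}f\int\mu^2(\Psi_*-\Psi)\,d\beta\le\iint_{\pO}f\int|\mu|(\Psi_*-\Psi)\,d\beta\le\frac{18\pi A_1}L+C_M\sqrt k+o(1).
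\]
Since $\Psi=\Psi^e+J$, formula \eqref{eq:formula} yields
\[
\iint_{\pO}K(\Theta)f\ge k+\frac{4\pi}3-C_M\Big(\frac1L+\sqrt\ell+\sqrt k\Big)\ge K(0.99).
\]
Thus $\Theta\ge0.99$ almost everywhere, and part (1) is proved.

\textbf{Generic non-convergence.} Fix $\tau>0$, and choose $f$ and $\varphi$ supported in $\{0<t<\tau\}$. For each $\e$, the functional
\[
\mathcal I_\e(T_0)=-\iint\big(E(T_\e)\partial_t\varphi+K(T_\e)\Delta\varphi\big)
\]
is continuous on $\mathcal X$ by Theorem~\ref{thm:ex}. By Theorem~\ref{thm:lim}, its limit points as $\e\to0$ have the form $\iint_{\pO}K(\Theta)f$.

The data with $T_0\le1$ near $\pO$ are dense in $\mathcal X$, and so are those with $T_0=6$ near $\pO$. By part (1), for every integer $i\ge1$ the open sets
\[
\bigcup_{\e<1/i}\{\mathcal I_\e>K(0.98)\},\qquad\bigcup_{\e<1/i}\{\mathcal I_\e<K(0.96)\}
\]
are dense. By Baire's theorem, their intersection over all $i$ and all $\tau\in\{1,\frac12,\frac13,\dots\}$ is a dense $G_\delta$ set.

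For $T_0$ in this set, $\mathcal I_\e(T_0)$ has no limit. Hence $T_\e$ does not converge in $L^1((0,\tau)\times\Omega)$ for any $\tau>0$. By the strong compactness in Theorem~\ref{thm:lim}, it does not converge in the sense of distributions either.
\end{proof}

\appendix

\section{Properties of the Planck function}

\begin{lemma}\label{lm:planck}
Let $c_0=15/\pi^4$ and $\nu>0$.
\begin{enumerate}
\item[(i)] The function $B''/B'$ is decreasing in $T$, and
\[
c_0\nu^2e^{-\nu/T}\le B'\le c_0\nu^2\min\{1,(1+\nu/T)^2e^{-\nu/T}\},\qquad0<\frac{B''}{B'}\le\frac\nu{T^2}.
\]
\item[(ii)] The function $\sigma(\theta,T)=(B(\theta)-B(T))/B'(\theta)$ is increasing in $\theta$.
\item[(iii)] The function $h(\theta,\tth)$ is jointly convex in $(\psi,\tp)=(B(\theta),B(\tth))$, and
\[
(\psi-\tp)^2\le2B'(\max\{\theta,\tth\})\,h(\theta,\tth).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With $x=\nu/T$,
\[
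B'=c_0\nu^2\frac{x^2e^{-x}}{(1-e^{-x})^2}=c_0\nu^2\frac{(x/2)^2}{\sinh^2(x/2)},\qquad\frac{B''}{B'}=\frac{x\coth(x/2)-2}T.
\]
Use $x/(1+x)\le1-e^{-x}\le x$, and the fact that $x\coth(x/2)-2$ is increasing with values in $(0,x]$.

(ii) We have $\partial_\theta\sigma=1-\sigma B''(\theta)/B'(\theta)$, which is positive for $\theta\le T$. For $\theta>T$, (i) gives
\[
\sigma\frac{B''(\theta)}{B'(\theta)}=\frac1{B'(\theta)}\int_T^\theta B'(s)\frac{B''(\theta)}{B'(\theta)}\,ds\le\frac1{B'(\theta)}\int_T^\theta B''(s)\,ds<1.
\]

(iii) In the variables $(\psi,\tp)$, the Hessian of $h$ has entries
\[
h_{11}=\frac1{B'(\theta)},\qquad h_{12}=-\frac1{B'(\tth)},\qquad h_{22}=\frac1{B'(\tth)}+\frac{(\psi-\tp)B''(\tth)}{B'(\tth)^3}.
\]
Its determinant is nonnegative if and only if $B'(\theta)\le B'(\tth)+(\psi-\tp)B''(\tth)/B'(\tth)$. This holds because, by (i), $B'$ is a concave function of $B$. The last inequality of the lemma follows from the formula for $h_{11}$ and Taylor's theorem.
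\end{proof}

\section{The div-curl lemma}

We use the following result of Murat and Tartar \cite{Ta}.

\begin{lemma}\label{lm:dc}
Let $Q\subset\mathbb R^m$ be bounded and open. Suppose that $U_i\rightharpoonup U$ and $V_i\rightharpoonup V$ weakly in $L^2(Q;\mathbb R^m)$, and that $\dv U_i$ and $\operatorname{curl}V_i$ are precompact in $H^{-1}(Q)$. Then $U_i\cdot V_i\to U\cdot V$ in the sense of distributions.
\end{lemma}

\end{document}
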